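\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\lap}{\lessapprox}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Defocusing NLS at the critical regularity]{Scattering theory at the critical regularity for the two dimensional nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing equation $iu_t+\Delta u=|u|^{2k}u$ on $\R^2$, whose critical regularity is $s_c=1-\frac1k$. For every integer $k\ge4$ we prove global well-posedness for all data in $\dot H^{s_c}$ and scattering for all data in $H^{s_c}$, with no symmetry, smallness or a priori bound assumed. For these powers this lowers the threshold of Miao and Zheng to the scaling exponent, and it includes the endpoint left open by the recent theorem of Wang for $s>s_c$. For $k=2,3$ the same conclusions hold under an extra regularity assumption weaker than any power of the frequency. The main step is that, for $k\ge4$, the energy below a frequency $\La$ is almost conserved up to time $\exp(\La^{11/20})$.
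\end{abstract}
\maketitle

\section{Introduction}

Let $k\ge2$ be an integer. We study the Cauchy problem
\begin{equation}\label{nls}
\begin{cases}(i\partial_t+\Delta)u=F(u):=|u|^{2k}u,\quad (t,x)\in\R\times\R^2,\\ u(0,x)=u_0(x).\end{cases}
\end{equation}
The scaling
\begin{equation}\label{scale}
u^\lambda(t,x)=\lambda^{-1/k}u(t/\lambda^2,x/\lambda)
\end{equation}
preserves the equation and the $\dot H^{s_c}$-norm of the data, where $s_c=1-\frac1k$. Regular solutions conserve the mass $\|u\|_2^2$ and the energy
$$E(u)=\int_{\R^2}\Big(\tfrac12|\nabla u|^2+\tfrac1{2k+2}|u|^{2k+2}\Big)dx,$$
but no conserved quantity is known at the level of $\dot H^{s_c}$. We say that a global solution \emph{scatters in $H^s$} if there are $u_\pm\in H^s(\R^2)$ with $\|u(t)-e^{it\Delta}u_\pm\|_{H^s}\to0$ as $t\to\pm\infty$.

Cazenave and Weissler \cite{CW} proved local well-posedness for $s\ge s_c$, and global existence and scattering are conjectured in this whole range. Scattering in $H^1$ is due to Nakanishi \cite{Na}, following the work of Ginibre and Velo \cite{GV} in higher dimensions. The theory below the energy space began with Bourgain's Fourier truncation method \cite{Bo} and the I-method of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. Colliander, Grillakis and Tzirakis \cite{CGT} obtained scattering for \eqref{nls} when $s>1-\frac1{4k-3}$. Miao and Zheng \cite{MZ} treated $|u|^pu$ for all real $p\ge\frac{11}4$, above a threshold that is at least $\max\{\frac{1+s_c}2,\frac p{p+1}\}$; see \cite{VZ,MMSZ} for general powers in higher dimensions.

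For radial data, Dodson \cite{Do1} reached every $s>s_c$ by long-time Strichartz estimates. Su and Zhao \cite{SZ} recently removed the radial assumption for the cubic equation on $\R^3$. Wang \cite{Wa} then did so for \eqref{nls}, for all $k\ge2$ and $s>s_c$. Neither paper covers $s=s_c$. As far as we know, the large data results at the critical regularity for powers between the mass-critical and energy-critical ones either assume that the critical norm stays bounded, as in \cite{KM,Yu}, or impose further conditions on the data, as in \cite{Do2,SW}.

Our main result is the following.

\begin{theorem}\label{thm1}
Let $k\ge4$ be an integer. For every $u_0\in\dot H^{s_c}(\R^2)$ the solution of \eqref{nls} is global. If $u_0\in H^s(\R^2)$ with $s\ge s_c$, then the solution scatters in $H^s(\R^2)$.
\end{theorem}

For the two remaining powers we go below every $H^s$ with $s>s_c$, though not to the endpoint.

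\begin{theorem}\label{thm2}
Let $k\in\{2,3\}$. There is a constant $C_k$ such that the conclusions of Theorem \ref{thm1} hold for all data that also satisfy
\begin{equation}\label{logreg}
\int_{\R^2}e^{2C_k\sqrt{\log(2+|\xi|)}}\,|\xi|^{2s_c}|\hat u_0(\xi)|^2d\xi<\infty.
\end{equation}
\end{theorem}

\begin{remark}
These theorems do not settle the whole conjecture. We do not prove the endpoint for $k=2,3$, nor scattering for data of infinite mass. Our bounds depend on the profile of $u_0$ and not only on its norm. The proof uses that $F$ is a polynomial, so it does not improve \cite{MZ} when $p$ is not an even integer.
\end{remark}

Let us describe the method. Choose a frequency $N$, and rescale it to a frequency $\La$ in such a way that the energy below $\La$ is small. One then has to control this energy for a time of order at least $(N/\La)^2$. When $s>s_c$, one can take $\La$ to be a power of $N$, so polynomially long times suffice. When $s=s_c$, we only know that the dyadic pieces of $u_0$ are square summable. This allows $\La=(\log N)^{k/2-}$ along a sequence of $N$. We therefore need almost conservation up to time $\exp(\La^\theta)$ with $\theta>\frac2k$.

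An induction over geometrically spaced frequencies, as in \cite{Do1,SZ,Wa}, gains a power of $\La$ at each of $O(\log\La)$ steps. This reaches the time $\exp(c\log^2\La)$ and gives Theorem \ref{thm2}. For Theorem \ref{thm1} we use the much denser frequencies $K_j\sim j^{9/5}$, which creates two difficulties.

First, we need an interaction Morawetz estimate between waves whose speeds have ratio close to one. We pair the mass of a fast wave with the energy of the slower part across a line, after smoothing both densities. This pairing is due to Su and Zhao \cite{SZ}, who use it for well separated frequencies, and a related one appears in \cite{Wa}. It descends from the bilinear virial identities of \cite{PV,CGT}.

Second, two waves far below $K_j$ can combine to reach $K_j$. To control this we show that radiation emitted at frequency $K_j$ has exponentially small amplitude, outside a controlled set of times. Here we split the Duhamel integral into the recent and the remote past, a classical device in scattering theory.

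The paper is organized as follows. Section 2 contains notation, standard estimates and an energy flux lemma. In Section 3 we prove the almost conservation law and deduce Theorem \ref{thm1}. Theorem \ref{thm2} is proved in Section 4.

\section{Preliminaries}

\subsection{Notations}
We write $X\lesssim Y$ if $X\le CY$, where $C$ depends only on $k$ unless stated otherwise. The dyadic number $\La$ is always sufficiently large, and $X\lap Y$ means $X\le C(\log\La)^CY$. We put
$$R=\lfloor\La^{1/10000}\rfloor,\qquad D=100k.$$
Any positive power of $R$ absorbs the loss in $\lap$. We write $\|\cdot\|_p$ for the $L^p(\R^2)$ norm, $L^qL^p$ for $L^q_tL^p_x$, and $L^q$ for $L^q_{t,x}$.

The \emph{spectrum} of a function is the support of its spatial Fourier transform, and $Q_a=[-a,a]^2$. For $0<a<b$, let $\pi_{a,b}$ be the even function that equals $1$ on $[0,a]$, vanishes on $[b,\infty)$, and is a rescaled copy of a fixed smooth decreasing step on $[a,b]$. Let $\Pi_{a,b}$ be the Fourier multiplier with symbol $\pi_{a,b}(\xi_1)\pi_{a,b}(\xi_2)$. For dyadic $N$ put
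$$P_{\le N}=\Pi_{N,2N},\qquad P_{>N}=1-P_{\le N},\qquad P_N=P_{\le N}-P_{\le N/2}.$$
On an interval with left endpoint $t_1$ we write $Gf(t)=\int_{t_1}^te^{i(t-s)\Delta}f(s)\,ds$.

\subsection{Strichartz estimates}
We use the dispersive estimate $\|e^{it\Delta}f\|_p\le|t|^{-(1-2/p)}\|f\|_{p'}$ for $p\ge2$, and the Strichartz estimates \cite{KT} for the pairs $(q,p)$ with $\frac1q+\frac1p=\frac12$ and $q>2$. The missing endpoint is replaced by the following lemma.

\begin{lemma}\label{end}
Let $r\ge4$, $|J|\le2e^r$ and $t_1\in J$. If $(i\partial_t+\Delta)\phi=f_1+f_2$ on $J$, then
$$\|\phi\|_{L^\infty L^2}+\|\phi\|_{L^4}+r^{-\frac12}\|\phi\|_{L^2L^r}\lesssim\|\phi(t_1)\|_2+\|f_1\|_{L^{4/3}}+r^{\frac12}\|f_2\|_{L^2L^{r'}}.$$
\end{lemma}
\begin{proof}
We have $\int_{|t|\le|J|}|t|^{-1+2/r}dt\lesssim r$. The dispersive estimate and Young's inequality give the $L^2L^{r'}\to L^2L^r$ bound, and $TT^*$ gives the homogeneous bound. The remaining cases follow from the Strichartz estimates and the Christ--Kiselev lemma \cite{CK}.
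\end{proof}

We also recall two known results.

\begin{lemma}[Local theory \cite{CW}]\label{local}
Each $u_0\in\dot H^{s_c}$ has a unique maximal solution $u\in C(I;\dot H^{s_c})\cap L^{4k}_{\rm loc}(I;L^{4k})$. On compact subintervals of $I$, $u$ depends continuously on $u_0$ in these norms and $|\nabla|^{s_c}u$ has finite Strichartz norms. If $\sup I<\infty$, then $\|u\|_{L^{4k}([0,\sup I)\times\R^2)}=\infty$. If $u_0\in H^s$ with $s\ge s_c$, then this regularity persists and the mass is conserved. Schwartz data give global solutions that lie in $C(\R;H^m)$ for all $m$.
\end{lemma}

\begin{lemma}[Interaction Morawetz estimate \cite{CGT,PV}]\label{mor}
If $u_0\in H^{s_c}$, then on every compact subinterval of $I$,
$$\|u\|_{L^5}^5\lesssim\|u_0\|_2^3\,\|u\|_{L^\infty\dot H^{1/2}}^2.$$
\end{lemma}

\subsection{Nonlinear estimate}
Let $u$ be a solution with Schwartz data, and put
$$v=P_{\le\La}u,\qquad z=P_{>\La}u.$$
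In this subsection we assume $E(v(t))\le R^{-200}$.

We first construct a weight that dominates all frequency truncations of $v$. Let
$$\mu_0(y)=\min\{\La,|y|^{-1},|y|^{-2}\},\qquad\mu(x)=\mu_0(x_1)\mu_0(x_2).$$
Then $\|\mu\|_1\lap1$. Since $\mu_0$ decreases in $|y|$ and $\mu_0(y/2)\le4\mu_0(y)$, we have $\mu*\mu\lap\mu$. Also $\mu_0(y-y')\le(1+\La|y'|)^2\mu_0(y)$.

Call a Fourier multiplier \emph{tame} if its kernel is a measure $\nu$ with $|\nu|*\mu\lap\mu$. Then $\nu$ has total variation $\lap1$, and sums and products of boundedly many tame multipliers are tame. The identity is tame, and so are smooth bump multipliers at any scale $N\ge1$. If $b-a\ge1$ and $2b\le M\lesssim\La$, at most two integrations by parts show that $\pi_{a,b}$ and $1_{\pm\xi>0}(1-\pi_{a,b})\pi_{M,2M}$ have kernels $O(\mu_0)$. Hence tensor products of such symbols are tame.

Define
$$U=(\mu*|v|^{k+2})^{\frac1{k+2}},\qquad\Om_0=U^{\frac{k+2}2},\qquad\Om_1=U^{k+1},\qquad\Om=(\Om_0\Om_1)^{\frac12}.$$

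\begin{lemma}\label{weights}
Let $\nu$ be $\mu$ or the kernel of a tame multiplier. Then
\begin{gather}
|\nu|*|v|\lap U,\qquad\|\Om_0(|\nu|*|f|)\|_2\lap\|\Om_0f\|_2,\label{w1}\\
\|U\|_\infty+\|U\|_{2k+2}\lap R^{-\frac{100}{k+1}},\qquad\|\Om_0\|_\infty\lap R^{-50},\qquad\|\Om_1\|_2\lap R^{-100}.\label{w2}
\end{gather}
In particular $U\le1$, $\|\Om\|_4\le\|\Om_0\|_4\le1$ and $U^{2k}\le\Om_0^2$. If $k\ge4$, then also
\begin{equation}\label{w3}
U^{2k}\le\Om^2=\Om_0\Om_1,\qquad U^{2k-1}\le\Om_0\Om.
\end{equation}
\end{lemma}
\begin{proof}
Since $v=P_{\le2\La}v$, we have $|v|\lesssim\mu*|v|$. Thus $|\nu|*|v|\lap\mu*|v|\lap U$ by H\"older's inequality. The second bound in \eqref{w1} follows from Cauchy--Schwarz and $|\nu|*\Om_0^2\lap\Om_0^2$, applied to the reflection of $\nu$. Bernstein's inequality on each dyadic piece gives $\|v\|_\infty\lap\|v\|_{2k+2}+\|\nabla v\|_2$, and \eqref{w2} follows by Young's inequality. The last claims compare powers of $U\le1$.
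\end{proof}

Let $N\le\La$ be dyadic, $V=P_{\le N}u$ and $\mathcal E=P_{\le N}F(u)-F(V)$. A direct computation gives
\begin{equation}\label{locen}
\partial_t\Big(\tfrac12|\nabla V|^2+\tfrac1{2k+2}|V|^{2k+2}\Big)+\sum_{\alpha=1}^2\partial_\alpha\im\big(\nabla\bar V\cdot\partial_\alpha\nabla V+\overline{F(V)}\partial_\alpha V\big)=\mathfrak r_N,
\end{equation}
where $\mathfrak r_N=\im(\nabla\bar V\cdot\nabla\mathcal E+\overline{F(V)}\mathcal E)$.

\begin{lemma}[Energy increment]\label{flux}
Let $v'=\Pi_{a,b}u$ with $b-a\ge1$ and $Db\le N$, and let $w=v-v'$. If $A(x)$ is real and bounded, with spectrum in $Q_{N/D}$, then at each time
$$\Big|\int A\,\mathfrak r_N\,dx\Big|\lap N^2\|A\|_\infty\big(\|\Om_0w\|_2^2+\|\Om_0z\|_2^2+\|z\|_{2k+2}^{2k+2}\big).$$
\end{lemma}
\begin{proof}
Assume $\|A\|_\infty=1$, so that $|\nabla A|\lesssim N$. Put $W=\mu*|w|$ and $\psi(f)=-\dv(A\nabla f)+AF(f)$. The integral equals $\im\int\overline{\psi(V)}\mathcal E$. The function $V-v'$ is $w$ if $N=\La$, and $P_{\le N}w$ otherwise. Hence
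$$|w|+|V-v'|+\mu*W\lap W\lap U,\qquad|\psi(V)-\psi(v')|\lap N^2W,\qquad|\psi(v')|\lap N^2U.$$
Since $F(v')$ has spectrum in $Q_N$,
$$\mathcal E=P_{\le N}\big(F(u)-F(v')\big)-\big(F(V)-F(v')\big).$$
Both differences are $\lap U^{2k}(W+|z|)+|z|^{2k+1}$. So the contribution of $\psi(V)-\psi(v')$ is
\begin{equation}\label{fl1}
\lap N^2\int\Big(U^{2k}(W^2+|z|^2)+U|z|^{2k+1}\Big)dx.
\end{equation}

The function $\psi(v')$ has spectrum in $Q_{N/4}$, so against it we may replace $\mathcal E$ by $F(u)-F(V)$. Expand both terms about $v'$. The linear part $F'(v')\cdot(u-V)$ has no spectrum in $Q_{N/2}$ and does not contribute. The remainder is $\lap U^{2k-1}(W^2+|z|^2)+|z|^{2k+1}$, which gives \eqref{fl1} again. Finally $U|z|^{2k+1}\le U^{2k}|z|^2+|z|^{2k+2}$, and we apply Lemma \ref{weights}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

\subsection{Almost conservation law}
We state the main estimate for all $k\ge2$, since Section 4 also uses it. Put
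$$T_\La=\exp(\La^{11/20})\quad(k\ge4),\qquad T_\La=\exp(c_0\log^2\La)\quad(k=2,3),$$
where $c_0=c_0(k)>0$ is small.

\begin{proposition}[Almost conservation law]\label{almost}
There are $\eta_*,C_0>0$ with the following property. Let $0<\eta\le\eta_*$ and $\La\ge\La_0(k,\eta)$, and let $u_0$ be a Schwartz function with
\begin{equation}\label{data}
E(P_{\le\La}u_0)+\La^{3/2}\|P_{>\La}u_0\|_{\dot H^{1/4}}^2\le\La^{-3/100},\qquad\|P_{>\La}u_0\|_{\dot H^{s_c}}\le\eta.
\end{equation}
Then on $[0,T_\La]$,
$$E(P_{\le\La}u(t))\le1,\qquad\|P_{>\La}u\|_{L^\infty\dot H^{s_c}}+\|P_{>\La}u\|_{L^{4k}}\le C_0\eta.$$
\end{proposition}

The proof is a continuity argument, completed in \S\ref{close}. For $T\le T_\La$ and dyadic $N>\La$, define on $[0,T]$
$$b_N=\|P_Nu\|_{L^\infty L^2}+\|P_Nu\|_{L^4}+\|\Om_0P_Nu\|_{L^2},\qquad\|b\|_\sigma^2=\sum_{N>\La}N^{2\sigma}b_N^2.$$
We assume that
\begin{equation}\label{boot}
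\sup_{[0,T]}E(v)\le R^{-200},\qquad\|b\|_{1/4}\le R^{-110}\La^{-3/4},\qquad\|b\|_{s_c}\le C_1\eta,
\end{equation}
where $C_1$ is chosen later and $C_1\eta_*\le1$. These quantities are continuous in $T$. Since $\La^{-3/100}\le R^{-300}$, the bounds hold strictly at $T=0$.

Interpolation and Bernstein's inequality give $\|P_Nu\|_{L^{4k}}\lesssim N^{s_c}b_N$. By the Littlewood--Paley inequality, \eqref{boot} therefore implies
\begin{equation}\label{zb}
\begin{gathered}
\|z\|_{L^\infty L^2}+\|z\|_{L^4}+\|\Om_0z\|_{L^2}\lesssim R^{-110}\La^{-1},\\
\|P_{>N}u\|_{L^\infty\dot H^{s_c}}+\|P_{>N}u\|_{L^{4k}}\lesssim C_1\eta\qquad(N\ge\La).
\end{gathered}
\end{equation}

{\bf Frequencies and windows.} If $k\le3$, let $K_j=D^j$ for all $j\ge0$. If $k\ge4$, let $j_*=10^8k$, $j_1=2j_*$, $B_0=D^{j_1}j_1^{-9/5}$ and
$$K_j=D^j\quad(0\le j\le j_1),\qquad K_j=B_0j^{9/5}\quad(j\ge j_1).$$
In both cases $K_{j+1}\le DK_j$, $K_j\gtrsim j^{9/5}$ and $K_{j+1}-K_j\gtrsim j^{4/5}$. For $k\ge4$ we also have
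\begin{equation}\label{Kj}
K_l\le B_0l^{9/5}\quad(l\ge1),\qquad K_{l+1}-K_l\ge2kK_{j_*+1}\quad(l\ge j_1).
\end{equation}
Let $j_\sharp$ be the largest $j$ with $D^3K_j\le\La$. For $1\le j\le j_\sharp$ put
$$\Pi_j=\Pi_{K_j,K_{j+1}},\qquad v_j=\Pi_ju,\qquad w_j=v-v_j,\qquad d_j=\Pi_{j+1}w_j=w_j-w_{j+1}.$$
By \eqref{boot},
\begin{equation}\label{wl2}
\|w_j(t)\|_2\lesssim R^{-100}K_j^{-1}.
\end{equation}
Let $n_j=R^j$. Then $K_{j_\sharp}\sim\La$ and $n_{j_\sharp}\ge T_\La$. A \emph{$j$-window} is an interval $[mn_j,(m+1)n_j]\cap[0,T]$ with $m\in\mathbb Z$. Windows of different levels are nested. All intervals below lie in $[0,T]$.

{\bf Norms.} Put $\kappa_j=R^{-20}j^{-1/2}$ and $r=r_j=j\log\La$, and define
\begin{align*}
\|\phi\|_{S_j}&=\|\phi\|_{L^\infty L^2}+\|\phi\|_{L^4}+\kappa_j^{-1}\|\Om_0\phi\|_{L^2}+j^{-1/2}\|\phi\|_{L^2L^r},\\
\|\cF\|_{\cN_j}&=\inf\big\{\|f_1\|_{L^{4/3}}+\kappa_j\|g\|_{L^2}+j^{1/2}\|f_2\|_{L^2L^{r'}}:\ |\cF|\le f_1+\Om_0g+f_2\big\}.
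\end{align*}
For functions with spectrum in $Q_{C\La}$, Bernstein's inequality gives $\|f\|_\infty\lesssim\|f\|_r$ and $\|f\|_{r'}\lesssim\|f\|_1$. For a $j$-window $J$ we also define, with norms over $J$,
$$Z_j(\phi;J)=K_j\|\Om\phi\|_{L^4L^2}+K_j^{1/2}\|\Pi_{j+1}\phi\|_{L^4L^\infty}+\La^{-1}\|\phi\|_{L^\infty L^4},$$
and we put $a_j=\La^{10}n_j^{-1/4}$.

We shall prove the following statements for $1\le j\le j_\sharp$. The second is made only for $k\ge4$.
\begin{itemize}
\item[$(A_j)$] $\|w_j\|_{S_j(J)}\le R^{-95}K_j^{-1}$ for every interval $J$ with $|J|\le n_j$.
\item[$(B_j)$] There are numbers $\beta_j(J)\ge0$, indexed by the $j$-windows, such that
$$Z_j(w_j;J)\le a_j+\beta_j(J),\qquad\Big(\sum_J\beta_j(J)^4\Big)^{1/4}\le R^{-95}.$$
\end{itemize}
For $j\le7$ we have $K_j\sim1$, $n_j\le R^7$ and $\|w_j\|_2+\|w_j\|_\infty\lap R^{-100}$. So $(A_j)$ follows from \eqref{w2} and H\"older's inequality in time, and $(B_j)$ holds with $\beta_j=0$.

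Now fix $8\le j\le j_\sharp$, write $j'=j-7$, and assume both statements at all levels up to $j'$. No implicit constant below depends on $j$. Subdividing an interval and using $(A_{j'})$, we get
\begin{equation}\label{prev}
\|w_{j'}\|_{S_j(J)}\lesssim R^{-91}K_j^{-1}\qquad(|J|\le2n_j).
\end{equation}

\subsection{The control of the nonlinearity}

\begin{proposition}\label{source}
There is a function $\cF=\cF^{\rm lin}+\cF^{\rm reg}+\cF^{\rm exc}$ with $(1-\Pi_{j-5})F(u)=(1-\Pi_{j-5})\cF$ and the following properties.
\begin{enumerate}
\item[(i)] $|\cF^{\rm lin}|\lap U^{2k}|w_{j'}|$.
\item[(ii)] $\cF^{\rm reg}$ has spectrum in $Q_\La$, and $\|\cF^{\rm reg}\|_{L^2L^1(J)}\le\La^{-10}$ if $|J|\le2n_j$. On $j$-windows,
$$\|\cF^{\rm reg}\|_{L^4L^1(J)}\le\La^{-10}\big(n_j^{-1/4}+\beta'(J)\big),\qquad\sum_J\beta'(J)^4\le1.$$
\item[(iii)] $|\cF^{\rm exc}|\le f_1+\Om_0g$, where $\|f_1\|_{L^{4/3}}+\kappa_j\|g\|_{L^2}\lap R^{-110}K_j^{-1}$ on all of $[0,T]$.
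\item[(iv)] If $k\ge4$, then $\|\cF\|_{L^1(J\times\R^2)}\lap\La n_j^{1/2}$ on each $j$-window.
\end{enumerate}
Consequently,
\begin{equation}\label{Nbound}
\|\cF\|_{\cN_j(J)}\lap R^{-110}K_j^{-1}\qquad(|J|\le2n_j).
\end{equation}
\end{proposition}

\begin{proof}
The bound \eqref{Nbound} follows from (i)--(iii), \eqref{prev} and $U^{2k}\le\Om_0^2$.

Let $\cF^{\rm lin}=F(v)-F(v_{j'})$, which satisfies (i). We put $F(u)-F(v)$ into $\cF^{\rm exc}$. It is $\lap U^{2k}|z|+|z|^{2k+1}$, and
$$\big\||z|^{2k+1}\big\|_{L^{4/3}}\le\|z\|_{L^4}\|z\|_{L^{4k}}^{2k},\qquad\big\||z|^{2k+1}\big\|_{L^2L^1}\le\|z\|_{L^\infty L^2}\|z\|_{L^{4k}}^{2k}.$$
By \eqref{zb} it satisfies (iii). If $k\ge4$, then \eqref{w2}, \eqref{w3}, \eqref{zb} and \eqref{prev} show that both of these terms have $L^2L^1$ norm at most $1$ on a $j$-window. So they satisfy (iv).

It remains to treat $F(v_{j'})$, whose spectrum lies in $Q_{(2k+1)K_{j-6}}$. If $k\le3$ or $j\le j_1+5$, it is annihilated by $1-\Pi_{j-5}$, and we take $\cF^{\rm reg}=0$. Assume then that $k\ge4$ and $j\ge j_1+6$.

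{\bf Step 1: Expansion.} Substitute $v_{j'}=v_{j_*}+\sum_{j_*\le l<j'}d_l$ into $F$. Up to conjugations, each term is
$$\mathcal T=d_{l_1}\cdots d_{l_m}v_{j_*}^{2k+1-m},\qquad l_1\ge\dots\ge l_m.$$
Call $\mathcal T$ \emph{active} if $\sum_aK_{l_a+2}>K_{j-6}$. Since $l_1<j'$, this forces $m\ge2$. The spectrum of $d_l$ lies in $Q_{K_{l+2}}$, so by \eqref{Kj} the inactive terms are annihilated by $1-\Pi_{j-5}$.

By convexity in $y$,
$$(x^{9/5}+y^{9/5})^{5/9}\le x+(2^{5/9}-1)y\le x+0.47y\qquad(0\le y\le x).$$
Iterating this and using \eqref{Kj}, we find that an active term has $j-6\le l_1+2+0.47\sum_{a\ge2}(l_a+2)$. Hence $j-l_1-\frac12\sum_{a\ge2}l_a\le8+2k-0.03j_*$, and so
\begin{equation}\label{gain}
(n_j/n_{l_1})^{1/2}\prod_{a\ge2}n_{l_a}^{-1/4}\le\La^{-100k}.
\end{equation}
Let $l_0$ be the least $l\ge j_*$ with $(2k+1)K_{l+2}>K_{j-6}$. Then $l_0<j'$ and $K_{l_0}\sim K_j$. Every active term has $l_1\ge l_0$.

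{\bf Step 2: Exceptional times.} Call an $l$-window $J$ \emph{bad} if $Z_l(w_l;J)>2a_l$. By $(B_l)$ there are at most $M_l=(R^{-95}/a_l)^4\le n_l$ bad $l$-windows. For $j_*\le l<j'$, let $\cB_l$ be the union of the bad windows of levels $j_*,\dots,l$. This set is covered by at most $2M_l$ windows of any given level $l'\ge l$. Since $a_{l'}\le a_l$, the hypotheses $(B_l)$ and $(B_{l'})$ give
\begin{equation}\label{onbad}
K_{l'}\|\Om w_{l'}\|_{L^4(\cB_l;L^2)}+K_l^{1/2}\|d_l\|_{L^4(\cB_l;L^\infty)}\lesssim R^{-95}\qquad(l\le l'\le j').
\end{equation}
Off $\cB_l$, Bernstein's inequality gives
\begin{equation}\label{offbad}
\|d_{l'}(t)\|_p\le\La^{12}n_{l'}^{-1/4}\qquad(t\notin\cB_l,\ j_*\le l'\le l,\ 4\le p\le\infty).
\end{equation}

Let $\Sigma_l$ be the sum of all terms with $m\ge2$, $l_2=l$ and $l_1\ge l_0$. We define
$$\cF^{\rm reg}=\sum_{\mathcal T\text{ active}}1_{t\notin\cB_{l_2}}\mathcal T,$$
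and we add $\sum_l1_{\cB_l}\Sigma_l$ to $\cF^{\rm exc}$. At each time, only inactive terms have been discarded.

{\bf Step 3: The estimate of $\cF^{\rm reg}$.} Put $Y_l=\|\Om d_l\|_2+\|d_l\|_\infty$. If $m=2$, then \eqref{w3} gives
$$\|\mathcal T\|_1\lap\|\Om d_{l_1}\|_2\|\Om_0\|_4\|d_{l_2}\|_4.$$
If $m\ge3$, place $d_{l_1}$ in $L^\infty$, place $d_{l_2}$ and $d_{l_3}$ in $L^4$, and place the other $2k-2$ factors in $L^{4k-4}$. Note that $\|v_{j_*}\|_{4k-4}\le1$, because $4k-4\ge2k+2$. In both cases \eqref{offbad} yields
$$\|\mathcal T(t)\|_1\lap\La^{24k}\,Y_{l_1}(t)\prod_{a\ge2}n_{l_a}^{-1/4}\qquad(t\notin\cB_{l_2}).$$

If $|J|\le2n_j$, then $(A_l)$ and $(A_{l+1})$ give $\|Y_l\|_{L^2(J)}\lap\La(n_j/n_l)^{1/2}$. If $J$ is a $j$-window, then $(B_l)$ and $(B_{l+1})$ give
$$\|Y_l\|_{L^4(J)}\lesssim\La^{10}(n_j/n_l)^{1/2}n_j^{-1/4}+\beta_l[J]+\beta_{l+1}[J].$$
Here $\beta_l[J]^4$ denotes the sum of $\beta_l(J')^4$ over the $l$-windows $J'\subset J$. There are at most $\La^{2k+1}$ terms $\mathcal T$, so \eqref{gain} proves (ii). The bound (iv) for $\cF^{\rm reg}$ follows by Cauchy--Schwarz in time.

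{\bf Step 4: The estimate of $\Sigma_l$.} In the terms with $l_1>l$, the top factor sums to $w_{\max(l+1,l_0)}-w_{j'}$. The other $2k$ factors sum to $v_{l+1}^{2k}-v_l^{2k}$, up to conjugations. The terms with $l_1=l$ sum to products with at least two factors $d_l$ and all other factors $v_l$. So, with $l^+=\max(l,l_0)$,
$$|\Sigma_l|\lap U^{2k-1}|d_l|\,W_l,\qquad W_l=|w_{l^+}|+|w_{l^++1}|+|w_{j'}|.$$
By \eqref{w3}, $1_{\cB_l}|\Sigma_l|\lap\Om_0g_l$ with $g_l=1_{\cB_l}|d_l|\,\Om W_l$. By \eqref{onbad},
$$\sum_l\|g_l\|_{L^2}\lesssim R^{-190}K_j^{-1}\sum_{l\le j}K_l^{-1/2}\lesssim R^{-190}j^{1/10}K_j^{-1}.$$
Since $\kappa_j\le j^{-1/2}$, this proves (iii).

Finally, let $J$ be a $j$-window. The set $J\cap\cB_l$ is covered by $M$ windows of level $l$, where $M\le2n_l$ and $M\le n_j/n_l$. Hence $M\lesssim n_j^{1/2}$. By \eqref{w3}, \eqref{onbad} and $(A_l)$,
$$\int_{J\cap\cB_l}\|\Sigma_l\|_1dt\lap|J|^{1/4}\|\Om W_l\|_{L^4(\cB_l;L^2)}\|\Om_0d_l\|_{L^2(J\cap\cB_l;L^2)}\lap n_j^{1/4}M^{1/2}\lesssim n_j^{1/2}.$$
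Summing over $l\le\La$ proves (iv).
\end{proof}

\subsection{Interaction Morawetz estimate}
Call a multiplier $P$ \emph{adapted} if it is a sum of at most four tame multipliers whose symbols are real, compactly supported, and each supported in one of the half-planes $\pm\xi_\alpha\ge K_{j-1}$. From
$$1-\pi(\xi_1)\pi(\xi_2)=(1-\pi(\xi_1))+\pi(\xi_1)(1-\pi(\xi_2))$$
we see that $(1-\Pi_j)P_{\le\La}$ is adapted, and so is $P_N$ for $N>\La$. For each of these there is another adapted multiplier equal to $1$ on its support.

\begin{proposition}\label{linear}
If $P$ is adapted and $|J|\le2n_j$, then
$$\|e^{it\Delta}P\phi_0\|_{S_j(J)}\lap\|\phi_0\|_2,\qquad\|GPf\|_{S_j(J)}\lap\|f\|_{\cN_j(J)}.$$
\end{proposition}

\begin{proof}
By symmetry we may assume that the symbol of $P$ is supported in $\xi_1\ge K_{j-1}$. Let $\phi$ have compact spectrum in this half-plane and solve $(i\partial_t+\Delta)\phi=\mathcal G$ on $J$. Put
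$$\mathcal I=\|\phi\|_{L^\infty L^2}^2+\int_J\!\int|\phi||\mathcal G|\,dx\,dt.$$
In Steps 1--3 we prove that
\begin{equation}\label{trans}
\|\Om_0\phi\|_{L^2}^2\lap\kappa_j^2\big(\mathcal I+j^{-1}\|\phi\|_{L^2L^r}^2\big).
\end{equation}

{\bf Step 1: A slow energy density.} Define $h$ by
$$4h=\min\{K_{j-1}-K_{j-2},\,K_{j-3}-K_{j-4}\},$$
so that $j^{4/5}\lesssim h\le K_{j-3}/4$. Let $N$ be dyadic with $DK_j\le N<2DK_j$. Put $V=P_{\le N}u$, $H=P_{\le N}F(u)$, $\tilde v=v_{j-3}$ and
$$e=\tfrac12|\nabla\tilde v|^2+\tfrac1{2k+2}|V|^{2k+2},\qquad q_\alpha=\im\big(\nabla\bar{\tilde v}\cdot\partial_\alpha\nabla\tilde v+\overline{F(V)}\partial_\alpha V\big).$$
Then $\int e\,dx\lap R^{-200}$. From \eqref{locen} and the equations for $V$ and $\tilde v$ we get $\partial_te+\dv q=\mathfrak r_N-\mathfrak r'$, where
$$\mathfrak r'=\im\big(\nabla\overline{(1-\Pi_{j-3})V}\cdot\nabla H+\nabla\bar{\tilde v}\cdot\nabla(1-\Pi_{j-3})H\big).$$

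Let $A(t,x_1)$ be real with $|A|\le1$ and with spectrum in $[-2h,2h]$. In each product in $\mathfrak r'$, one factor has no spectrum inside $Q_{K_{j-3}}$. So in $\int A\mathfrak r'dx$, only frequencies outside $Q_{K_{j-4}}$ of the other factor contribute, and we may apply $1-\Pi_{j-5}$ to both factors. We may then replace $F(u)$ by $\cF$, and replace $u$ by $w_{j'}$ in $V$ and $\tilde v$. Each derivative costs $K_j$, and the resulting kernels are $\lap K_j\mu$. By \eqref{w1}, \eqref{prev} and \eqref{Nbound},
$$\int_J\Big|\int A\mathfrak r'dx\Big|dt\lap K_j^2\int_J\!\int(\mu*|w_{j'}|)|\cF|\lap K_j^2\|w_{j'}\|_{S_j}\|\cF\|_{\cN_j}\lap R^{-200}.$$
For $\mathfrak r_N$ we use Lemma \ref{flux} with $v'=v_{j'}$, together with \eqref{zb}, \eqref{prev} and $\|z\|_{L^{2k+2}}^{2k+2}\le\|z\|_{L^4}^2\|z\|_{L^{4k}}^{2k}$. Altogether,
\begin{equation}\label{err}
\int_J\Big|\int A(\mathfrak r_N-\mathfrak r')dx\Big|dt\lap R^{-200}.
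\end{equation}
Since $V-\tilde v=(P_{\le N}-\Pi_{j-3})w_{j'}$, we also have
\begin{equation}\label{err2}
\int_J\!\int|V|^{2k}|\nabla(V-\tilde v)|^2\lap K_j^2\|\Om_0w_{j'}\|_{L^2}^2\lesssim R^{-200}.
\end{equation}

{\bf Step 2: Monotonicity.} Fix a real even Schwartz function $\chi_0$ on $\R$ with $\|\chi_0\|_{L^2}=1$ and spectrum in $[-1,1]$. Let $\chi(y)=h^{1/2}\chi_0(hy)$, $\sigma=\chi^2$, and
$$[f](t,y)=\int_{\R^2}\sigma(y-x_1)f(t,x)\,dx.$$
Put $\rho=|\phi|^2$ and $\mathsf p=2\im(\bar\phi\,\partial_1\phi)$. Plancherel's theorem, applied to $\chi(y-x_1)\phi$ and to $\chi(y-x_1)\nabla\tilde v$, gives at every $(t,y)$
$$[\mathsf p]\ge2(K_{j-1}-h)[\rho],\qquad[\im(\nabla\bar{\tilde v}\cdot\partial_1\nabla\tilde v)]\le(K_{j-2}+h)[|\nabla\tilde v|^2].$$
For the rest of $q_1$ we use $|V|^{2k+1}|\nabla V|\le\epsilon K_j|V|^{2k+2}+(\epsilon K_j)^{-1}|V|^{2k}|\nabla V|^2$ with a small fixed $\epsilon$, and the smallness of $\|V\|_\infty$. With $\mathsf e=h|\nabla\tilde v|^2+K_j|V|^{2k+2}$, we obtain
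\begin{equation}\label{pos}
[\mathsf p][e]-[\rho][q_1]\ge[\rho]\Big(c[\mathsf e]-CK_j^{-1}\big[|V|^{2k}|\nabla(V-\tilde v)|^2\big]\Big).
\end{equation}

Consider
$$\mathcal M(t)=\iint_{y>y'}[\rho](t,y)\,[e](t,y')\,dy\,dy',\qquad0\le\mathcal M\lap R^{-200}\|\phi\|_2^2.$$
Its derivative is the $y$-integral of the left side of \eqref{pos}, plus two errors. The error from $\mathcal G$ is at most $2\int e\int|\phi||\mathcal G|$. The other error is $\int A(\mathfrak r_N-\mathfrak r')dx$, where $A$ is the convolution of $\sigma$ with a function bounded by $\|\phi\|_2^2$. Thus $A$ has spectrum in $[-2h,2h]$, and \eqref{err} applies. Since $[\rho]\lesssim h\|\phi\|_2^2\le K_j\|\phi\|_2^2$, the last term in \eqref{pos} is controlled by \eqref{err2}. Integrating in time,
$$\int_J\!\iint(\sigma*\sigma)(x_1-x_1')\,|\phi(t,x)|^2\,\mathsf e(t,x')\,dx\,dx'dt\lap R^{-200}\mathcal I.$$
The same holds for every translate of $\phi$, and $\sigma*\sigma\gtrsim h$ on $[-c/h,c/h]$. We may therefore replace $\sigma*\sigma$ by any translate of $\omega(y)=h(1+h|y|)^{-2}$.

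{\bf Step 3: Recovering the weight.} Write $\{f\}(x_1)=\int_{\R^2}\omega(x_1-x_1')f(x')dx'$. Let $M_0\in(h/2,h]$ be dyadic, and let $f=P_{\le M_0}\tilde v=P_{\le M_0}V$. By the fundamental theorem of calculus in $x_2$ and Jensen's inequality,
$$\sup_{x_2}|f|^{k+2}\lesssim\|f\|_{L^{2k+2}_{x_2}}^{k+1}\|\partial_2f\|_{L^2_{x_2}}\lesssim\{|V|^{2k+2}\}^{\frac12}\{|\nabla\tilde v|^2\}^{\frac12}\le(hK_j)^{-\frac12}\{\mathsf e\}.$$
For dyadic $M>M_0$, $P_M\tilde v$ is the convolution of $\nabla\tilde v$ with a kernel $O(M(1+M|x|)^{-10})$. By Cauchy--Schwarz,
$$|P_M\tilde v|^2\lesssim h^{-1}\{|\nabla\tilde v|^2\}\le h^{-2}\{\mathsf e\}.$$
Only $O(\log\La)$ values of $M$ occur, and $|\tilde v-f|\le1$. Moreover $(hK_j)^{-1/2}+h^{-2}\lesssim j^{-1}$. Hence $|\tilde v|^{k+2}\lap j^{-1}\{\mathsf e\}$, and Step 2 gives, uniformly in $a\in\R^2$,
$$\int_J\!\int|\tilde v(x-a)|^{k+2}|\phi|^2\lap R^{-200}j^{-1}\mathcal I.$$
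For $v-\tilde v=w_{j-3}$ we use $|w_{j-3}|\le1$, H\"older's inequality and \eqref{wl2}:
$$\int|w_{j-3}(x-a)|^{k+2}|\phi|^2dx\le\|w_{j-3}\|_2^{2-4/r}\|\phi\|_r^2\lesssim R^{-200}j^{-2}\|\phi\|_r^2.$$
Integrating both bounds against $\mu(a)\,da$ proves \eqref{trans}.

{\bf Step 4: Conclusion.} Lemma \ref{end} and \eqref{trans} prove the proposition for free solutions and for sources in $L^{4/3}+L^2L^{r'}$. They prove the same bounds for the advanced Duhamel integral. Now let $\phi=GP(\Om_0g)$. By duality with these bounds,
$$\|\phi\|_{L^\infty L^2}+\|\phi\|_{L^4}+j^{-1/2}\|\phi\|_{L^2L^r}\lap\kappa_j\|g\|_{L^2}.$$
Then \eqref{trans} and \eqref{w1} give
$$\|\Om_0\phi\|_{L^2}^2\lap\kappa_j^2\big(\kappa_j^2\|g\|_{L^2}^2+\|\Om_0\phi\|_{L^2}\|g\|_{L^2}\big),$$
so $\|\Om_0\phi\|_{L^2}\lap\kappa_j^2\|g\|_{L^2}$.
\end{proof}

\subsection{The control of $Z_j$}\label{close}

\begin{proposition}\label{induct}
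The statement $(A_j)$ holds, and so does $(B_j)$ if $k\ge4$.
\end{proposition}

\begin{proof}
Let $P=(1-\Pi_j)P_{\le\La}$, so that $(i\partial_t+\Delta)w_j=P\cF$. By Proposition \ref{linear}, \eqref{wl2} and \eqref{Nbound}, we have $\|w_j\|_{S_j(J)}\lap R^{-100}K_j^{-1}$ for $|J|\le n_j$. This gives $(A_j)$.

Now let $k\ge4$ and let $J$ be a $j$-window. Let $\tilde J$ be the union of $J$ and the preceding window, if there is one, and let $t_1$ be the left endpoint of $\tilde J$. On $\tilde J$,
$$w_j=\phi^0+\zeta-iGP\cF,\qquad\phi^0=e^{it\Delta}w_j(0),\qquad\zeta=-i\int_0^{t_1}e^{i(t-s)\Delta}P\cF(s)\,ds.$$
We abbreviate $Z(\phi)=Z_j(\phi;J)$. By $\|\Om\|_4\le1$ and Bernstein's inequality,
\begin{equation}\label{Zeasy}
Z(\phi)\lap K_j\|\phi\|_{L^4(J\times\R^2)}+\La^{-1}\|\phi\|_{L^\infty L^4(J)}.
\end{equation}

{\bf $\bullet$ The free part.} We have $\|\partial_t\phi^0\|_4\lesssim\La^2\|\phi^0\|_4$. So on any interval of length at least $1$, $\sup\|\phi^0\|_4^4\lesssim\La^2\int\|\phi^0\|_4^4dt$. The global Strichartz estimate, \eqref{wl2} and \eqref{Zeasy} give
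$$\Big(\sum_JZ(\phi^0)^4\Big)^{1/4}\lap R^{-100}.$$

{\bf $\bullet$ The remote past.} If $t\in J$ and $0\le s<t_1$, then $t-s\ge n_j$. By the dispersive estimate and Proposition \ref{source}(iv),
$$\|\zeta(t)\|_\infty\lap\sum_{1\le m\le T}\frac{\La n_j^{1/2}}{mn_j}\lesssim\La^2n_j^{-1/2}.$$
Also $\zeta=e^{i(t-t_1)\Delta}w_j(t_1)-\phi^0$ is a free solution with $\|\zeta\|_2\le1$. So $\|\Om_0\zeta\|_{L^2(J\times\R^2)}\le1$ by Proposition \ref{linear}. We now use
$$\|\Om\zeta\|_{L^4L^2}^2\le\|\Om_0\zeta\|_{L^2}\|\Om_1\|_{L^\infty L^2}\|\zeta\|_{L^\infty},\qquad\|\zeta\|_4^2\le\|\zeta\|_2\|\zeta\|_\infty,$$
and $\|\zeta\|_{L^4L^\infty}\le n_j^{1/4}\|\zeta\|_{L^\infty}$. This gives $Z(\zeta)\lap\La^3n_j^{-1/4}$.

{\bf $\bullet$ The estimate of $\cF^{\rm exc}$.} By \eqref{Zeasy}, Bernstein's inequality and Proposition \ref{linear},
$$Z(GP\cF^{\rm exc})\lap K_j\|\cF^{\rm exc}\|_{\cN_j(\tilde J)}.$$
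By Proposition \ref{source}(iii), the $\ell^2$ sum of these numbers over $J$ is $\lap R^{-110}$.

{\bf $\bullet$ The estimate of $\cF^{\rm lin}$ and $\cF^{\rm reg}$.} Since $\|e^{it\Delta}Pf\|_\infty\lap\min\{\La^2,|t|^{-1}\}\|f\|_1$, on $\tilde J$ we have
\begin{equation}\label{disp}
\|GPf\|_{L^\infty}\lap j\|f\|_{L^\infty L^1}.
\end{equation}
For $\phi=GP(\Om_1g)$, \eqref{disp} and \eqref{w2} give
$$\|\Om_1\phi\|_{L^\infty L^2}\lap jR^{-200}\|g\|_{L^\infty L^2},\qquad\|\phi\|_{L^\infty}\lap jR^{-100}\|g\|_{L^\infty L^2}.$$
For $\phi=GP(\Om_0g)$, Proposition \ref{linear} gives
$$\|\Om_0\phi\|_{L^2}\lap R^{-40}j^{-1}\|g\|_{L^2},\qquad\|\phi\|_{L^2L^\infty}+\|\phi\|_{L^\infty L^2}\lap R^{-20}\|g\|_{L^2}.$$
Apply Stein's interpolation theorem \cite{St}, with the weights $\Om_0^{1-\vartheta}\Om_1^{\vartheta}$, at $\vartheta=\frac12$. For $\phi=GP(\Om g)$ we obtain
$$\|\Om\phi\|_{L^4L^2}\lap R^{-120}\|g\|_{L^4L^2},\qquad\|\phi\|_{L^4L^\infty}+\|\phi\|_{L^\infty L^4}\lap j^{1/2}R^{-60}\|g\|_{L^4L^2}.$$
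The powers of $j$ cancel in the first bound. Since $j\lesssim K_j\le\La$,
\begin{equation}\label{Z1}
Z(GP(\Om g))\lap R^{-60}K_j\|g\|_{L^4L^2(\tilde J)}.
\end{equation}
For sources in $L^2L^1$, Proposition \ref{linear} bounds the same three norms with a factor $\lap j$. Interpolating with \eqref{disp} in the same way,
\begin{equation}\label{Z2}
Z(GPf)\lap\La^2\|f\|_{L^4L^1(\tilde J)}.
\end{equation}

By \eqref{w3}, $\cF^{\rm lin}=\Om g$ with $|g|\lap\Om|w_{j'}|$. The interval $\tilde J$ contains at most $2R^7$ windows of level $j'$, and $a_{j'}=R^{7/4}a_j$. So \eqref{Z1} and $(B_{j'})$ give
$$Z(GP\cF^{\rm lin})\lap R^{-56}a_j+R^{-60}\beta_{j'}[\tilde J].$$
By \eqref{Z2} and Proposition \ref{source}(ii), $Z(GP\cF^{\rm reg})$ is at most $\La^{-7}n_j^{-1/4}$ plus a sequence of $\ell^4$ norm at most $\La^{-7}$.

Adding the five contributions, we bound $Z(w_j)$ by $a_j$ plus a sequence of $\ell^4$ norm $\lap R^{-100}$. This is $(B_j)$.
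\end{proof}

\begin{proof}[Proof of Proposition \ref{almost}]
By induction, $(A_j)$ and Proposition \ref{linear} hold for $j=j_\sharp$. For this $j$ we have $T\le n_j$ and $K_j\sim\La$, so $\|\Om_0w_j\|_{L^2}\lesssim R^{-115}\La^{-1}$ on $[0,T]$. Lemma \ref{flux} with $N=\La$, $A=1$ and $v'=v_j$, together with \eqref{zb}, gives
$$|E(v(t))-E(v(0))|\lap R^{-220}.$$
This strictly improves the first bound in \eqref{boot}.

Next let $N>\La$. If $N\le D\La$, then $P_NF(v_j)=0$ and
$$|F(u)-F(v_j)|\lesssim(|v_j|+|w_j|)^{2k}(|w_j|+|z|)+|z|^{2k+1}.$$
If $N>D\La$, let $N'\ge\La$ be the largest dyadic number not exceeding $N/(16k)$. Then $P_NF(P_{\le N'}u)=0$ and
$$|F(u)-F(P_{\le N'}u)|\lesssim|P_{>N'}u|\big(|v|^{2k}+|z|^{2k}+|P_{>N'}u|^{2k}\big).$$
In each case the source is bounded by $\Om_0g+f_1$, where $f_1$ consists of the terms that contain no factor $v$, $v_j$ or $w_j$.

We estimate the contributions of the data and of $f_1$ to $\|P_Nu\|_{L^\infty L^2}+\|P_Nu\|_{L^4}$ by the usual Strichartz estimates, which have no logarithmic loss. All other contributions to $b_N$ are estimated by Proposition \ref{linear}, where a factor $\kappa_j$ absorbs the logarithms. Thus $b_N\lesssim\|P_Nu_0\|_2+\|f_1\|_{L^{4/3}}+R^{-19}\|g\|_{L^2}$, and \eqref{zb} gives
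$$b_N\lesssim\|P_Nu_0\|_2+\big(R^{-1}+(C_1\eta)^{2k}\big)\sum_{M>\La,\ M\ge N/D}b_M+1_{N\le D\La}R^{-130}\La^{-1}.$$
By Schur's test, for $\sigma\in\{\frac14,s_c\}$,
$$\|b\|_\sigma\le C\|P_{>\La}u_0\|_{\dot H^\sigma}+C\big(R^{-1}+(C_1\eta)^{2k}\big)\|b\|_\sigma+CR^{-130}\La^{\sigma-1},$$
where $C$ does not depend on $C_1$. Take $C_1=8C$, then $\eta_*$ small, then $\La_0$ large. By \eqref{data}, the other two bounds in \eqref{boot} also improve strictly. So \eqref{boot} holds with $T=T_\La$, and \eqref{zb} completes the proof.
\end{proof}

\subsection{Global well-posedness}
From now on implicit constants may depend on $u_0$. By time reversal it suffices to consider positive times.

\begin{proposition}\label{global}
Let $k\ge4$, $u_0\in\dot H^{s_c}$ and $0<\eta\le\eta_*$. There are arbitrarily large dyadic $N$ such that the solution exists on $[0,N^{10k}]$ and satisfies there
\begin{equation}\label{final}
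E(P_{\le N}u(t))\le N,\qquad\|P_{>N}u\|_{L^\infty\dot H^{s_c}}+\|P_{>N}u\|_{L^{4k}}\le C_0\eta.
\end{equation}
In particular the solution is global.
\end{proposition}

\begin{proof}
For dyadic $N$ put
$$\gamma_N^2=N^{2s_c}\int\min\Big\{\frac{|\xi|^2}{N^2},\frac{|\xi|^{1/2}}{N^{1/2}}\Big\}|\hat u_0(\xi)|^2d\xi.$$
Let $\La\le N$ be dyadic, and rescale by \eqref{scale} with $\lambda=N/\La$. We use the Gagliardo--Nirenberg inequality $\|f\|_{2k+2}^{2k+2}\lesssim\|f\|_{2k}^{2k}\|\nabla f\|_2^2$ and the embedding $\dot H^{s_c}\subset L^{2k}$. They give
\begin{equation}\label{resc}
E(P_{\le\La}u_0^\lambda)+\La^{3/2}\|P_{>\La}u_0^\lambda\|_{\dot H^{1/4}}^2\lesssim\La^{2/k}\gamma_N^2.
\end{equation}
Also $\|P_{>\La}u_0^\lambda\|_{\dot H^{s_c}}=\|P_{>N}u_0\|_{\dot H^{s_c}}\to0$ as $N\to\infty$.

Since $\frac14<s_c<1$, we have $\sum_N\gamma_N^2\lesssim\|u_0\|_{\dot H^{s_c}}^2$. The sum of $1/\log N$ over dyadic $N\ge2$ diverges. So $\gamma_N^2\le1/\log N$ for arbitrarily large $N$. For such $N$, choose $\La\sim(\log N)^{15/8}$. Because $k\ge4$, the right side of \eqref{resc} is $O(\La^{-1/30})$. Hence, for large $N$, \eqref{data} holds with strict inequalities. Moreover
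$$T_\La\ge\exp\big(c(\log N)^{33/32}\big)\ge\lambda^2N^{10k}.$$

Approximate $u_0^\lambda$ in $\dot H^{s_c}$ by Schwartz functions, which then also satisfy \eqref{data}. Apply Proposition \ref{almost} and pass to the limit by Lemma \ref{local}. Undoing the scaling multiplies the energy by $\lambda^{2/k}\le N$. So \eqref{final} holds on the part of $[0,N^{10k}]$ where $u$ exists. By Bernstein's inequality, \eqref{final} bounds the $L^{4k}$ norm of $u$ there. Lemma \ref{local} then shows that $u$ exists on all of $[0,N^{10k}]$.
\end{proof}

\subsection{Scattering}\label{scat}
This subsection uses only $k\ge2$ and the conclusion of Proposition \ref{global}. Let $u_0\in H^s$ with $s\ge s_c$, and put $X=L^{2k(k+1)}_tL^{2k+2}_x$. The Strichartz and Sobolev inequalities give $\|e^{it\Delta}f\|_X\lesssim\|f\|_{\dot H^{s_c}}$. As in \cite{CW2}, the dispersive and Hardy--Littlewood--Sobolev inequalities give
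\begin{equation}\label{exotic}
\|GF(u)\|_X\le C\|u\|_X^{2k+1},
\end{equation}
where $C$ depends only on $k$. As in \cite{Wa}, we look for a time from which the free evolution is small.

Take $N$ as in Proposition \ref{global} and put $T=N^{10k}$. On $[0,T]$, mass conservation and \eqref{final} give $\|u\|_{\dot H^{1/2}}^2\lesssim N$. So $\|u\|_{L^5}^5\lesssim N$ by Lemma \ref{mor}. Since $\|P_{\le N}u\|_\infty\lesssim N$, we get
$$\big\||P_{\le N}u|^{2k+1}\big\|_{L^2L^1}\lesssim N^{2k}.$$
We also have
$$\big\||P_{>N}u|^{2k+1}\big\|_{L^2L^1}\le\|P_{>N}u\|_{L^\infty L^2}\|P_{>N}u\|_{L^{4k}}^{2k}\lesssim1.$$
By Young's inequality, the function
$$\Phi(t)=\int_0^t\min\{N^2,(t-\tau)^{-1}\}\|F(u(\tau))\|_1d\tau$$
satisfies $\|\Phi\|_{L^2(0,T)}\lesssim N^{2k}\log N$. For large $N$ we can therefore choose $t_1\in[T/2,T]$ with $\Phi(t_1)\le N^{-1}$.

For $t\ge t_1$ write
$$e^{i(t-t_1)\Delta}u(t_1)=e^{i(t-t_1)\Delta}P_{>N}u(t_1)+e^{it\Delta}P_{\le N}u_0+\zeta(t).$$
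In $X([t_1,\infty))$, the first term has norm at most $C\eta$ with $C=C(k)$. The norm of the second tends to $0$ as $N\to\infty$, because $t_1\to\infty$. Duhamel's formula and the dispersive estimate give $\|\zeta(t)\|_\infty\lesssim\Phi(t_1)$. Also $\zeta$ is a free solution with $L^2$ norm at most $2\|u_0\|_2$. Hence
$$\|\zeta\|_X\le\|\zeta\|_{L^{2k+2}L^{2+2/k}}^{1/k}\|\zeta\|_{L^\infty}^{1-1/k}\lesssim N^{-1/2}.$$
Choose $\eta$ small and then $N$ large. By \eqref{exotic} and a continuity argument, $u\in X([t_1,\infty))$. Thus $u\in X([0,\infty))$.

Finally, let $(q,p)=(2+\frac2k,2k+2)$, which is a Strichartz pair. The fractional product rule \cite{ChW} and H\"older's inequality give
$$\|\langle\nabla\rangle^sF(u)\|_{L^{q'}L^{p'}}\lesssim_s\|u\|_X^{2k}\|\langle\nabla\rangle^su\|_{L^qL^p}.$$
Split $[0,\infty)$ into finitely many intervals on which $\|u\|_X$ is small. The Strichartz estimates then show that $\langle\nabla\rangle^su\in L^qL^p([0,\infty))$. Therefore $\int_0^\infty e^{-i\tau\Delta}F(u(\tau))d\tau$ converges in $H^s$, and $u$ scatters to
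$$u_+=u_0-i\int_0^\infty e^{-i\tau\Delta}F(u(\tau))\,d\tau.$$
This completes the proof of Theorem \ref{thm1}. \qed

\section{Proof of Theorem \ref{thm2}}

Let $k\in\{2,3\}$. Proposition \ref{almost} was proved for these $k$ with $T_\La=\exp(c_0\log^2\La)$, using neither \eqref{w3} nor $(B_j)$. Since $\frac14<s_c<1$ and the weight in \eqref{logreg} grows more slowly than any power, \eqref{logreg} gives
$$\gamma_N\lesssim e^{-C_k\sqrt{\log N}}.$$
Choose $\La\sim e^{C_k\sqrt{\log N}}$. The right side of \eqref{resc} is then $O(\La^{-1})$, so \eqref{data} holds strictly for all large $N$. If $c_0C_k^2\ge20k+4$, then for large $N$
$$T_\La\ge N^{c_0C_k^2/2}\ge\lambda^2N^{10k}.$$
The approximation argument in the proof of Proposition \ref{global} now gives \eqref{final} and global existence. Scattering follows from \S\ref{scat}. \qed

\end{document}
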